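\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\la{\langle}
\def\ra{\rangle}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\X{\mathbb{X}}
\def\A{\mathbb{A}}
\newcommand{\ord}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\av}{av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
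\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Irreversible molecular dynamics]{Irreversible molecular dynamics at a crossing of two confining energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a semiclassical matrix Schr\"odinger operator whose two electronic levels cross and are both confining, so that the spectrum is discrete. The nuclei have one anharmonic and at least three harmonic degrees of freedom. We prove that, on the time scale $h^{-2}$, the survival amplitude of a typical vibrational state is an exponential given by the Fermi golden rule, and that the occupation probabilities obey the Pauli master equation. At high enough energy they relax to the microcanonical distribution. There is no reservoir, and the potentials are smooth and independent of $h$. The convergence holds in measure with respect to the parameters of the molecule.
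\end{abstract}

\maketitle

{\it Keywords:} Born-Oppenheimer approximation; eigenvalue crossing; survival probability; Pauli master equation; thermalization.

{\it Subject classifications:} 81Q20; 81V55; 82C10; 35Q41.

\section{Introduction}

The subject of this paper is the long-time behaviour of an isolated molecule in which two electronic levels cross. In the Born-Oppenheimer approximation, such a molecule is described by a matrix operator $H$, made of two Schr\"odinger operators $P_j=-h^2\Delta+V_j$ and a coupling of size $h$.

When $V_1$ confines and $V_2$ dissociates, the bound states of $P_1$ turn into resonances. In dimension one, their widths are known at and above the crossing \cite{FMW1,FMW2,AFH}. Briet and Martinez \cite{BrMa1,BrMa2} related resonances to the dynamics: the survival amplitude of a bound state is an exponential plus a small remainder, even at the energy of the crossing. In this situation the decay comes from the continuous spectrum of $P_2$. What leaves the well goes to infinity and does not return.

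Here we suppose that {\it both} levels confine, which is the situation of internal conversion without dissociation. Then $H$ has discrete spectrum, and every survival amplitude is almost periodic. Since Bixon and Jortner \cite{BiJo}, the theory of radiationless transitions has rested on the principle that the dense vibrational spectrum of a polyatomic molecule nevertheless acts as a continuum. One then computes with the golden rule and with Pauli's master equation \cite{Pa,vH}. The obstacle to a proof is that a transition takes a time $h^{-2}$, that is, about $h^{-1}$ vibrational periods. During this time the nuclei stay in a bounded region and pass the crossing about $h^{-1}$ times, and all the resulting waves can interfere.

We prove this principle for molecules with one anharmonic mode and $n-1\geq 3$ displaced harmonic modes. Let $\phi_y$ be the eigenvector of the decoupled operator attached to an invariant torus $y$ of one of the two levels. We show that, as $h\to0$ and for every $t\geq0$,
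\be\label{intro1}
\la e^{-itH/h^2}\phi_y,\phi_y\ra=e^{-it\lambda_y/h^2}e^{-t\Sigma(y)}+o(1),
\ee
where $\lambda_y$ is the eigenvalue and $2\,{\rm Re}\,\Sigma(y)$ is the golden rule rate. We also find where the probability goes. For any bounded function $a$ of the electronic level and of the vibrational actions,
\be\label{intro2}
\la \hat a\, e^{-itH/h^2}\phi_y,e^{-itH/h^2}\phi_y\ra=(e^{tL}a)(y)+o(1),
\ee
where $L$ generates an explicit Markov process that jumps back and forth between the tori of the two levels. Thermalization follows by letting $t\to\infty$. The errors tend to $0$ in measure with respect to $y$ and to the parameters of the potentials (see Theorem \ref{mainth}).

The known results on propagation through crossings (see, e.g., \cite{Ha,LaTe,FLR}) concern a bounded number of passages. Markovian limits have been derived for systems coupled to an infinite reservoir \cite{Da}, and for a particle in an infinite random medium \cite{Sp,ErYa}. Decay into a dense discrete spectrum is proved in \cite{AlPe} for Friedrichs models, where a single level is coupled to all the others. For periodic media, see \cite{GrMa}, where the limit is conditional on a conjecture about lattice points, and \cite{GuSa}. To our knowledge, \eqref{intro2} is the first derivation of the Pauli equation for a confined Schr\"odinger operator with a fixed number of degrees of freedom and fixed smooth potentials.

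The proof never estimates a correlation function of order higher than four. It has three steps.

First, the harmonic modes give a bound on the four-point function. It says that the integrated coupling is a rough path with values in a Schatten class. The multiplicative sewing argument \cite{Ly,FPM} then controls the full propagator up to times $h^{-2}$, without loss. Sewing was used in a weak coupling problem by Gubinelli and Sanjay \cite{GuSa}, and a related dyadic treatment of the Dyson series is due to Black, Drogin and Hern\'andez \cite{BDH}.

Second, we multiply the coupling by independent signs on small cells of phase space. It becomes a Wigner matrix with operator entries, and the moment method for such matrices (see \cite{Sh,Spe}) gives the Markov property.

Third, we remove the signs. A shear of size $h$ of a potential well moves its eigenvalues by $\ord(h^3)$ only, but it multiplies the coupling by a phase of order one. We show that these phases approximate every pattern of signs. Since a displacement of size $h$ does not affect convergence in measure, the theorem follows.

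The paper is organized as follows. Section 2 contains the assumptions and the results, and Section 3 some reductions. The first step is carried out in Sections 4 and 5, the second in Sections 6 and 7, and the third in Section 8. Two appendices contain the approximation lemma for the phases and the proof of thermalization.

\section{Assumptions and main result}

On $L^2(\R^n)\oplus L^2(\R^n)$, let
$$
H=\begin{pmatrix}P_1&hW\\ hW^*&P_2\end{pmatrix},\qquad P_j=-h^2\Delta+V_j(x),
$$
and let $H_0=P_1\oplus P_2$. We write $x=(x_1,x')$.

{\bf Assumption (A1)} One has $n\geq4$ and
$$
V_1=v_1(x_1)+\frac14\sum_{i=2}^n\omega_i^2x_i^2,\qquad
V_2=v_2(x_1)+\frac14\sum_{i=2}^n\omega_i^2(x_i-d_i)^2+c,
$$
with $\omega_i>0$, $c\in\R$, and fixed $d_i\neq0$.

{\bf Assumption (A2)} $W=a_0(x_1)+ia_1(x_1)hD_{x_1}$, where $a_0,a_1$ are real, smooth, and bounded with all their derivatives. We set $w=a_0+ia_1\xi_1$.

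{\bf Assumption (A3)} Two smooth wells $v_1^0,v_2^0$ are given. Each has exactly one critical point, a non-degenerate minimum with value $0$. Each satisfies $v_j^0(x)\geq x^2/C-C$ and has bounded derivatives of order $\geq2$. Moreover $\inf|(v_2^0-v_1^0)'|>0$.

{\bf Assumption (A4)} The well $v_j$ is a {\it shear} of $v_j^0$:
\be\label{shear}
v_j\big(x+m_j(v_j^0(x))\big)=v_j^0(x),\qquad m_j(E)=\varepsilon_0e^{-E^2}\sum_{k\geq0}\zeta_{j,k}\frac{E^k}{k!},
\ee
with $\zeta_{j,k}\in[-1,1]$.

Thus both turning points at energy $E$ are moved by $m_j(E)$. This is the classical way of deforming a well without changing its periods \cite[\S12]{LaLi}. The difference $v_j-v_j^0$ is $\ord(\varepsilon_0)$ in the Schwartz space. We fix $\varepsilon_0>0$ so small that $v_1,v_2$ have the properties listed in (A3), uniformly for $|\zeta_{j,k}|\leq2$. For instance, $v_1^0=x^2$ and $v_2^0=(x-1)^2$ give arbitrarily small analytic perturbations of two displaced harmonic oscillators.

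The parameters of the molecule are $\omega$, $c$ and $m=(m_1,m_2)$. They do not depend on $h$. We denote by $\E$ the integral for the product probability under which $\omega$ is uniform in a compact box of $(0,\infty)^{n-1}$, $c$ has a density in $C_0^\infty(\R)$, and each $\zeta_{j,k}$ is uniform in $[-1,1]$.

We have $P_1=\sum_iP_{1,i}$ and $P_2=\sum_iP_{2,i}+c$, where $P_{j,i}$ acts on $x_i$ and its symbol $p_{j,i}$ has minimum $0$. Let $I^j_i$ be the action variable of $p_{j,i}$, that is, the area enclosed by the orbit divided by $2\pi$. The invariant tori of the two levels are labelled by
$$
y=(j,I)\in\cY:=\{1,2\}\times(0,\infty)^n,
$$
and we equip $\cY$ with the Lebesgue measure. A point of phase space lies on the two tori $y_j=(j,I^j(x,\xi))$, $j=1,2$. We denote by $\cE(y)$ the energy of the torus $y$, and by $\la q\ra_y$ the average of a function $q$ over its angles.

For $y=(j,I)$, let $\phi_y$ be the normalized product eigenfunction of $P_j$ with quantum numbers $k_i=\lfloor I_i/h\rfloor$, placed in the $j$-th component. Let $\lambda_y$ be its eigenvalue. For a function $a$ on $\cY$, let $\hat a$ be the operator that multiplies $\phi_y$ by the mean of $a$ over the cube $\{j\}\times(hk+[0,h)^n)$.

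To describe the limit, set $f:=V_2-V_1$ and, for $y=(j,I)$,
\be\label{defSigma}
\Sigma(y):=\int_0^\infty\big\la|w|^2e^{i(-1)^j\sigma f}\big\ra_y\,d\sigma,\qquad
\Gamma(y):=2\,{\rm Re}\,\Sigma(y)=2\pi\big\la|w|^2\delta(f)\big\ra_y,
\ee
\be\label{defL}
(\cK a)(y):=2\pi\big\la|w|^2a(y_{3-j})\,\delta(f)\big\ra_y,\qquad L:=\cK-\Gamma.
\ee
The equation $\partial_ta=La$ is the Pauli master equation. The system stays on a torus for an exponential time of rate $\Gamma$. It then jumps, at a point of the crossing $\{f=0\}$, to the torus of the other level through that point. In Section 3 we check that these objects and the semigroup $e^{tL}$ are well defined.

Our main result is the following.

\begin{theorem}\label{mainth}
Assume {\bf (A1)-(A4)}, and set $\psi_y(t):=e^{-itH/h^2}\phi_y$. Then, for all $E_0>0$, $t_0>0$ and $a\in L^\infty(\cY)$,
\be\label{main1}
\lim_{h\to0}\ \sup_{0\leq t\leq t_0}\E\int_{\cE\leq E_0}\Big|\la\psi_y(t),\phi_y\ra-e^{-it\lambda_y/h^2}e^{-t\Sigma(y)}\Big|\,dy=0,
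\ee
\be\label{main2}
\lim_{h\to0}\ \sup_{0\leq t\leq t_0}\E\int_{\cE\leq E_0}\Big|\la\hat a\,\psi_y(t),\psi_y(t)\ra-(e^{tL}a)(y)\Big|\,dy=0.
\ee
\end{theorem}

Let $a_{\rm mc}(E):=\int_\cY a\,\delta(\cE-E)\,dy\big/\int_\cY\delta(\cE-E)\,dy$ be the microcanonical average of $a$ over both levels.

\begin{corollary}\label{therm}
Assume moreover that $a_0$ and $a_1$ have no common zero. Let $E_*$ be such that, for all values of the parameters, $f$ takes both signs on every torus of energy larger than $E_*$ (such an $E_*$ exists). Then
$$
\lim_{t\to+\infty}\ \lim_{h\to0}\ \E\int_{E_*<\cE\leq E_0}\big|\la\hat a\,\psi_y(t),\psi_y(t)\ra-a_{\rm mc}(\cE(y))\big|\,dy=0.
$$
\end{corollary}

\begin{remark}
The absolute values are inside the integrals. The results therefore describe one molecule in one pure initial state, outside a set of molecules and states whose measure tends to $0$. In particular, along a suitable sequence $h\to0$ they hold for almost every molecule. They remain true for any probability that is absolutely continuous with respect to ours. Some parameters are exceptional: if $\omega_2=\omega_3$, a combination of these two modes decouples and gives an additional conservation law.
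\end{remark}

\begin{remark}
The decay rate is of order $h^2$ and the mean level spacing is of order $h^n$, so the criterion of \cite{BiJo} suggests that the theorem holds for $n\geq3$. We do not settle the case $n=3$. The proof uses the separable form (A1), and it gives no rate of convergence.
\end{remark}

\section{Preliminaries}

We write $\la s\ra=(1+|s|^2)^{1/2}$, and $\Op$ denotes the semiclassical Weyl quantization. We use freely the symbolic calculus, the functional calculus, and Egorov's theorem for bounded times \cite{DiSj,Zw}. We also use the Bohr-Sommerfeld rule for a non-degenerate simple well \cite{HeRo}: in a bounded range of energies, the $k$-th eigenvalue of $P_{j,1}$ is the energy of the orbit of action $h(k+\frac12)$, up to $\ord(h^2)$. In particular, the gaps between these eigenvalues are at least $h/C$.

\medskip
{\bf The master equation.} Set $\Theta(I):=(I_2I_3I_4)^{-1/4}$. This function is square integrable on bounded sets.

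\begin{lemma}\label{torus}
Let $q=q_1(x_1,\xi_1)q'(x',\xi')$, with $q_1$ bounded and $q'$ smooth. For $y$ in a bounded set, one has
$$
|\la qe^{i\sigma f}\ra_y|\leq C\la\sigma\ra^{-3/2}\,\Theta(I)\,\la|q_1|\ra_y,
$$
with $C$ independent of $q_1$.
\end{lemma}

\begin{proof}
Up to a constant, $f=(v_2-v_1)(x_1)-\frac12\sum_{i\geq2}\omega_i^2d_ix_i$. On the torus, $x_i$ is a constant plus $2\sqrt{I_i/\omega_i}\cos\theta_i$. Stationary phase in $\theta_2,\theta_3,\theta_4$ gives the factor $\prod_{i=2}^4\la\sigma\sqrt{I_i}\ra^{-1/2}$.
\end{proof}

Hence the function
$$
\Gamma_j[q](I):=\int_\R\la qe^{i(-1)^j\sigma f}\ra_{(j,I)}\,d\sigma=2\pi\la q\,\delta(f)\ra_{(j,I)}
$$
is well defined for such $q$, and $|\Sigma|+\Gamma\leq C\Theta$. Since $\nabla f\neq0$, the measure $d\nu:=(2\pi)^{1-n}|w|^2\delta(f)\,dxd\xi$ is well defined too. Its images under $y_1$ and $y_2$ have density $\Gamma$, and \eqref{defL} means that
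$$
\int a'\,\cK a\,dy=\int\big(a'(y_1)a(y_2)+a'(y_2)a(y_1)\big)d\nu.
$$
In particular,
\be\label{dirichlet}
\int\bar a\,La\,dy=-\int|a(y_1)-a(y_2)|^2d\nu.
\ee
On the support of $\nu$ we have $\cE(y_1)=\cE(y_2)$. We may thus work on a bounded set $\{\cE\leq E\}$, where
\be\label{Lbounds}
\|La\|_2\leq2\|\Gamma\|_2\|a\|_\infty,\qquad \|La\|_1\leq2\|\Gamma\|_2\|a\|_2.
\ee
Restricting $\nu$ to $\{\Gamma(y_1)\leq M,\ \Gamma(y_2)\leq M\}$ gives a bounded symmetric Markov generator $L_M$. By Duhamel's formula, $e^{tL_M}a$ converges in $L^1$ as $M\to\infty$, for bounded $a$. The limit $e^{tL}a$ is a bounded solution of the master equation, and by \eqref{dirichlet} it is the only one. The operators $e^{tL}$ form a symmetric semigroup of contractions of every $L^p$. By \eqref{Lbounds},
\be\label{taylorL}
\|e^{\delta L}a-a-\delta La\|_1\leq C\delta^2\|a\|_\infty.
\ee

\medskip
{\bf Energy cutoff.} Choose $\chi\in C_0^\infty(\R;[0,1])$ such that, for all values of the parameters, every $\chi(p_{j,i})$ equals $1$ on $\{\xi^2+\min(V_1,V_2)\leq E_0+2\}$. Set
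$$
B_0:=\chi(P_{1,1})W\chi(P_{2,1}),\qquad D_0:=\prod_{i\geq2}\chi(P_{1,i})\chi(P_{2,i}),
$$
and let $H_\chi$ be the operator $H$ with $W$ replaced by $B_0\otimes D_0$. For $g\in C_0^\infty((-\infty,E_0+1))$, the functional calculus gives $g(H)-g(H_0)=\ord(h)$ and $(H-H_\chi)g(H)=\ord(h^\infty)$. By Duhamel's formula,
$$
\psi_y(t)=e^{-itH_\chi/h^2}\phi_y+\ord(h)\qquad(\cE(y)\leq E_0,\ 0\leq t\leq t_0).
$$
From now on we replace $H$ by $H_\chi$, and $w$ by $w\prod_{j,i}\chi(p_{j,i})$. This changes neither $\Sigma$ nor $e^{tL}a$ on $\{\cE\leq E_0\}$.

Fix $\Lambda$ such that $\chi(p_{j,i})=0$ when $I^j_i\geq\Lambda-1$. Let $\cY_\Lambda:=\{1,2\}\times(0,\Lambda)^n$, and let $\cH_h$ be the span of the $\phi_y$ with $y\in\cY_\Lambda$. This space is invariant and has dimension $\ord(h^{-n})$. We restrict the dynamics to it. The cubes cut by the boundary of $\cY_\Lambda$ have total volume $\ord(h)$ and do not affect any limit below.

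\medskip
{\bf The frequencies.} Fix $u_0\in(0,1]$ such that $u_0\omega_i\leq\pi$ on the whole box, and set
$$
s_i(u):=|\sin(\omega_iu/2)|,\qquad \Omega(u):=\big(s_2(u)s_3(u)s_4(u)\big)^{-9/10}.
$$
By independence, $\E\,\Omega(u)\leq C$ for $|u|\geq u_0$. Therefore $\int_{u_0}^\infty\Omega(u)u^{-11/10}du$ is finite for almost every $\omega$. The integrands in Theorem \ref{mainth} are bounded, so it suffices to treat the set of $\omega$ where this integral is at most a given constant. We write $\E'$ for the integral over $c$ and over $\omega$ in this set. There,
\be\label{dioph}
\int_{u_0\leq|u|\leq S}\Omega(u)\,du\leq CS^{11/10}\qquad\text{for all }S>0.
\ee

\medskip
{\bf Norms and symbols.} Until Section 8, the shear $m$ is fixed and arbitrary. For operators depending on $(\omega,c)$ we set
$$
\tau(Y):=h^n\,\E'\tr Y,\qquad\|Y\|_p:=\tau(|Y|^p)^{1/p},
$$
and $\|Y\|$ denotes the supremum of the operator norms. These norms are unitarily invariant and satisfy H\"older's inequality. On $\cH_h$ we have $\tau(1)\leq C$. For an operator $B$ on $L^2(\R_{x_1})$ we set $\|B\|_p:=(h\tr|B|^p)^{1/p}$.

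Let $\cZ$ be the space of triples $(y,\omega,c)$ with $y\in\cY_\Lambda$, with the measure $\E'\!\int dy$. Set $(\diag Y)(y):=\la Y\phi_y,\phi_y\ra$. The maps $a\mapsto\hat a$ and $\diag$ are contractions for every $L^p$ norm, and $\diag\hat a\to a$ in $L^p(\cZ)$ if $a\in L^p$, $p<\infty$. Consequently $\|\hat a\hat a'-\widehat{aa'}\|_p\to0$ for $a\in L^p$ and $a'\in L^\infty$.

We say that a norm-bounded family $Q$ {\it has the symbol} $q\in L^2\cap L^\infty$ if $\|Q-\Op(q)\|_2\to0$. Recall that $\|\Op(q)\|_2=\|q\|_2$, when each degree of freedom carries the measure $dx_id\xi_i/2\pi$. Approximating by $C_0^\infty$ functions, we obtain the following rules.
\begin{itemize}
\item Symbols add and multiply, and $Q^*$ has the symbol $\bar q$. In particular, $\|Q\|_4=\|Q^*Q\|_2^{1/2}\to\|q\|_4$.
\item For fixed $\sigma$, $e^{i\sigma P_j}Q$ has the symbol $e^{i\sigma(\xi^2+V_j)}q$.
\item If $a\in L^2\cap L^\infty$ lives on the level $j$, then $\hat a$ has the symbol $a(y_j)$.
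\end{itemize}
The same notion applies on $L^2(\R_{x_1})$. We denote by $b_0$ the symbol of $B_0$.

\section{Correlation functions}

We call {\it admissible} an operator $A=g(\omega,c)\,B\otimes D$ such that:
\begin{itemize}
\item $g$ is smooth;
\item $B$ is a Hilbert-Schmidt operator on $L^2(\R_{x_1})$, independent of $(\omega,c)$;
\item $D$ is independent of $c$, and its Weyl symbol converges in ${\mathcal S}(\R^{2n-2})$ as $h\to0$, uniformly in $\omega$.
\end{itemize}
Set $A(t):=e^{itP_1/h^2}Ae^{-itP_2/h^2}$. For admissible $A_1,\dots,A_4$, define
$$
\cC_2:=h^{-2}\tau\big(A_1(t_1)A_2(t_2)^*\big),\qquad
\cC_4:=h^{-4}\tau\big(A_1(t_1)A_2(t_2)^*A_3(t_3)A_4(t_4)^*\big).
$$
All time intervals are contained in $[0,t_0]$.

\begin{proposition}\label{four}
There is a constant $C$, independent of $h$, of $m$ and of the $B_l$, such that for every interval $J$,
$$
\int_{J^4}|\cC_4|\,dt_1\cdots dt_4\leq C|J|^{5/3}\prod_{l=1}^4\|B_l\|_4.
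$$
\end{proposition}

\begin{proof}
We use the variables
$$
u=\frac{t_2-t_1}h,\qquad u'=\frac{t_4-t_1}h,\qquad\kappa=\frac{t_1-t_2+t_3-t_4}{h^2},
$$
for which $h^{-4}dt_1\cdots dt_4=dt_1\,du\,du'\,d\kappa$. The trace is a product of three factors.

The factor coming from $x_1$ is at most $\prod\|B_l\|_4$, by H\"older's inequality.

The only factor that depends on $c$ is $g_1\bar g_2g_3\bar g_4e^{-ic\kappa}$. Its integral in $c$ is $\ord(\la\kappa\ra^{-5})$.

For the harmonic factor, let $P_j':=\sum_{i\geq2}P_{j,i}$. Let ${\mathsf R}_r$ be the linear Hamiltonian flow of $P_1'$, and ${\mathsf T}_z$ the Weyl translation by $z\in\R^{2n-2}$. With $d:=(d_2,\dots,d_n,0,\dots,0)$ we have $P_2'={\mathsf T}_dP_1'{\mathsf T}_{-d}$. Hence
$$
e^{irP_1'/h}De^{-irP_2'/h}=D^r\,{\mathsf T}_{{\mathsf R}_{-r}d}\,{\mathsf T}_{-d},
$$
where the symbol of $D^r$ is that of $D$ composed with ${\mathsf R}_r$. This symbol is bounded in $\mathcal S$ uniformly for $r\in\R$. Up to a phase, the product of the four harmonic operators is therefore $\Op(q){\mathsf T}_z$, with $q$ bounded in $\mathcal S$ and $z=\sum_l(-1)^{l+1}{\mathsf R}_{-t_l/h}d$. Its trace, multiplied by $h^{n-1}$, is a Fourier transform of $q$ at a point of norm $|z|/h$. So it is $\ord(\la z/h\ra^{-3})$. Since $d_i\neq0$,
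$$
C|z|\geq\Big|\sum_l(-1)^le^{i\omega_it_l/h}\Big|=\big|(1-e^{i\omega_iu})(1-e^{i\omega_iu'})\big|+\ord(h|\kappa|).
$$
Thus $\la s_i(u)s_i(u')/h\ra\leq C\la z/h\ra\la\kappa\ra$, and we get
\be\label{point}
h^4|\cC_4|\leq C\la\kappa\ra^{-2}\,{\mathcal J}(u,u')\prod_l\|B_l\|_4,\qquad
{\mathcal J}:=\E'\prod_{i=2}^4\Big\la\frac{s_i(u)s_i(u')}h\Big\ra^{-1}.
\ee
It remains to integrate $\mathcal J$ over $|u|,|u'|\leq|J|/h$. We distinguish three regions.

(a) If $|u|,|u'|\leq u_0$, then ${\mathcal J}\leq C(h/|uu'|)^{2/3}$. The integral is at most $C\min(|J|,h)^{2/3}$.

(b) If $|u|\leq u_0<|u'|$, then
\be\label{regb}
{\mathcal J}\leq C\la u/h\ra^{-27/10}\,\E'\Omega(u')\leq C\la u/h\ra^{-27/10}.
\ee
The integral is at most $C|J|$. The same holds with $u$ and $u'$ exchanged.

(c) If $|u|,|u'|>u_0$, then ${\mathcal J}\leq h^{27/10}\E'(\Omega(u)\Omega(u'))$. By \eqref{dioph}, the integral is at most $Ch^{1/2}|J|^{11/5}$.

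Each bound is $\ord(|J|^{2/3})$, and the integration in $t_1$ gives another factor $|J|$.
\end{proof}

To compute the limit, we need to average over the tori.

\begin{lemma}\label{averaging}
If $Q$ has the symbol $q$, and $\la q\ra$ denotes its torus average on the level $j$, then
$$
\Big\|\int_Je^{itP_j/h^2}Qe^{-itP_j/h^2}dt-|J|\,\widehat{\la q\ra}\Big\|_2\to0.
$$
\end{lemma}

\begin{proof}
The operator $\widehat{\la q\ra}$ commutes with $P_j$, so we may assume that $\la q\ra=0$. Replacing $Q$ by $Q_S:=S^{-1}\int_0^Se^{irP_j/h}Qe^{-irP_j/h}dr$ changes the integral by $\ord(hS)$. By Egorov's theorem, $\|Q_S\|_2$ tends to the $L^2$ norm of the classical average of $q$ over the time $S$. For almost every $(I,\omega)$, the frequencies of the torus are rationally independent. By the mean ergodic theorem, this norm tends to $0$ as $S\to\infty$.
\end{proof}

\begin{proposition}\label{wick}
Suppose that $B_l$ has a symbol $b_l$, and let $w_l$ be the symbol of $A_l$. Write $\ell_{kl}:=|J_k\cap J_l|$. Then
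\be\label{wick2}
\int_{J_1\times J_2}\cC_2\ \to\ \ell_{12}\int_\R\Big(\E'\!\int w_1\bar w_2e^{-i\sigma f}\frac{dxd\xi}{(2\pi)^n}\Big)d\sigma,
\ee
\be\label{wick4}
\begin{aligned}
\int_{J_1\times\dots\times J_4}\cC_4\ \to\ &\ell_{12}\ell_{34}\,\E'\!\int\Gamma_1[w_1\bar w_2]\,\Gamma_1[w_3\bar w_4]\,dI\\
&+\ell_{23}\ell_{41}\,\E'\!\int\Gamma_2[\bar w_2w_3]\,\Gamma_2[\bar w_4w_1]\,dI.
\end{aligned}
\ee
Suppose that the domain is restricted by prescribing the signs of $t_1-t_2$ and $t_3-t_4$. Then the $\sigma$-integrals in \eqref{wick2} and in the first term of \eqref{wick4} are restricted to the corresponding half-lines. The second term is replaced by a quantity whose modulus has upper limit at most $C\ell_{23}\ell_{41}\prod\|b_l\|_4$. The symmetric statement holds for $t_2-t_3$ and $t_4-t_1$.
\end{proposition}

\begin{proof}
Set $t_1=t_2+h^2\sigma$. Then
$$
A_1(t_1)A_2(t_2)^*=e^{it_2P_1/h^2}Q_\sigma e^{-it_2P_1/h^2},\qquad Q_\sigma:=e^{i\sigma P_1}A_1e^{-i\sigma P_2}A_2^*,
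$$
and $Q_\sigma$ has the symbol $w_1\bar w_2e^{-i\sigma f}$. The number $\tau(Q_\sigma)$ is a Hilbert-Schmidt scalar product, so it tends to the integral of this symbol. The integration in $c$ gives $\tau(Q_\sigma)=\ord(\la\sigma\ra^{-2})$, and \eqref{wick2} follows.

In \eqref{wick4}, the regions (a) and (c) contribute $o(1)$. In the region $|u|\leq u_0<|u'|$, set also $t_3=t_4+h^2\sigma'$. Then $h^{-4}dt_1\cdots dt_4=dt_2\,dt_4\,d\sigma\,d\sigma'$. By \eqref{point} and \eqref{regb},
\be\label{dom}
h^4|\cC_4|\leq C\la\sigma\ra^{-27/10}\la\sigma+\sigma'\ra^{-2}\prod\|B_l\|_4,
\ee
so we may take the limit at fixed $(\sigma,\sigma')$. The domain of $(t_2,t_4)$ is then $(J_1\cap J_2)\times(J_3\cap J_4)$, up to a set of measure $\ord(h)$. Lemma \ref{averaging}, applied in $t_2$ and in $t_4$, gives the first term. By cyclicity of the trace, the region $|u'|\leq u_0<|u|$ gives the second term in the same way.

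In the first region, the sign conditions are conditions on $\sigma$ and $\sigma'$. In the second one we simply integrate the analogue of \eqref{dom}.
\end{proof}

By a {\it test function} we mean a finite sum of functions on $\cZ$, each living on one level and equal to a product of a smooth function of $(\omega,c)$, a $C_0^\infty$ function of $I_1$, and a $C_0^\infty$ function of $(I_2,\dots,I_n)$. Test functions are dense in $L^2(\cZ)$. If $a$ is a test function and $A$ is admissible, then $\hat aA$ and $A\hat a$ are sums of admissible operators. Here $\hat a$ acts through the level $1$ on the left and through the level $2$ on the right.

\section{Estimates on the propagator}

Let $B$ be any operator on $L^2(\R_{x_1})$, independent of $(\omega,c)$, whose matrix between the eigenbases of $P_{2,1}$ and $P_{1,1}$ involves only quantum numbers smaller than $\Lambda/h$. We consider the dynamics on $\cH_h$ with the coupling $A:=B\otimes D_0$. In the interaction picture and in the rescaled time, the propagator $U_J$ over $J=[s,t]$ is given by
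$$
\partial_tU_{[s,t]}={\mathcal V}(t)U_{[s,t]},\qquad U_{[s,s]}=1,\qquad
{\mathcal V}(t):=-\frac ih\begin{pmatrix}0&A(t)\\A(t)^*&0\end{pmatrix}.
$$
Given $t$ and $a$, we define two elements of $L^1(\cZ)^2$:
\be\label{defF}
F_h(m,B):=\big(\diag U_{[0,t]},\ \diag(U_{[0,t]}^*\hat aU_{[0,t]})\big),\qquad F(m):=(e^{-t\Sigma},\ e^{tL}a).
\ee
Theorem \ref{mainth} reduces to the statement that $\|F_h(m,B_0)-F(m)\|_1$ tends to $0$ in the mean over $m$, uniformly in $t$.

Set
$$
X_J:=\int_J{\mathcal V}(r)\,dr,\qquad\X_J:=\iint_{r,r'\in J,\ r>r'}{\mathcal V}(r){\mathcal V}(r')\,dr\,dr',\qquad\A_J:=\X_J-\tfrac12X_J^2.
$$
Both $X_J$ and $\A_J=\frac12(\X_J-\X_J^*)$ are skew-adjoint, so $Z_J:=e^{X_J}e^{\A_J}$ is unitary. By Proposition \ref{four},
\be\label{rough}
\|X_J\|_4\leq C|J|^{5/12}\|B\|_4,\qquad\|\X_J\|_2\leq C|J|^{5/6}\|B\|_4^2.
\ee
The second bound also holds in bilinear form, with two different operators $B$. For $k=1,2,3$, we write $O_k$ for an operator whose $L^{4/k}$ norm is at most $C|J|^{5k/12}$. By H\"older's inequality, $O_1O_2$ and $O_2O_1$ are $O_3$.

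\begin{proposition}\label{sewing}
With constants depending only on bounds for $\|B\|_4$ and $\|B'\|_4$, one has
\be\label{expZ}
Z_J=1+O_1=1+X_J+O_2=1+X_J+\X_J+O_3,\qquad U_J=Z_J+O_3.
\ee
If $J$ is divided into $N$ consecutive equal intervals $J_1,\dots,J_N$, then
\be\label{prodZ}
\|U_J-Z_{J_N}\cdots Z_{J_1}\|_1\leq CN^{-1/4}.
\ee
If $U_J'$ is the propagator associated with $B'$, then
\be\label{cont}
\|U_J-U_J'\|_1\leq C\|B-B'\|_4^{1/5}.
\ee
\end{proposition}

\begin{proof}
Taylor's formula and the spectral theorem give
$$
e^{X_J}=1+O_1=1+X_J+O_2=1+X_J+\tfrac12X_J^2+O_3.
$$
For real $x$ we have $|e^{ix}-1|\leq\min(|x|,2|x|^{1/2})$ and $|e^{ix}-1-ix|\leq2|x|^{3/2}$. Since $\A_J=O_2$, it follows that $e^{\A_J}-1$ is both $O_1$ and $O_2$, and that it equals $\A_J+O_3$. This gives the expansions of $Z_J$.

Let $J_-$ and $J_+$ be the first and second halves of $J$. Then
$$
X_J=X_{J_+}+X_{J_-},\qquad\X_J=\X_{J_+}+\X_{J_-}+X_{J_+}X_{J_-}.
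$$
As $(Z_{J_+}-1)(Z_{J_-}-1)=X_{J_+}X_{J_-}+O_3$, we obtain
$$
\|Z_{J_+}Z_{J_-}-Z_J\|_{4/3}\leq C|J|^{5/4}.
$$
Let $Z^{(k)}$ be the ordered product of the operators $Z$ over the $2^k$ dyadic subintervals of $J$. All the factors are unitary, so we can refine them one at a time:
$$
\|Z^{(k+1)}-Z^{(k)}\|_{4/3}\leq C2^k(2^{-k}|J|)^{5/4}.
$$
For fixed $h$, $\mathcal V$ is bounded, and thus $Z^{(k)}\to U_J$ in norm. Summing over $k$ gives $U_J=Z_J+O_3$. Then \eqref{prodZ} follows, again by unitarity.

For skew-adjoint operators one has $\|e^Y-e^{Y'}\|_1\leq\|Y-Y'\|_1$. Hence \eqref{rough} and \eqref{prodZ} give $\|U_J-U_J'\|_1\leq C(N^{-1/4}+N\|B-B'\|_4)$. We optimize in $N$.
\end{proof}

In particular, $F_h(m,B_0)$ is equicontinuous in $t$, uniformly in $m$. So is $F(m)$, by \eqref{Lbounds}. It is therefore enough to treat a fixed rational $t$. From now on, all time intervals have rational endpoints.

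\begin{proposition}\label{area}
Suppose that $B$ has a symbol $b$ with $|b|=|b_0|$. Then, with $J_i$ as in \eqref{prodZ} and $C$ independent of $B$,
$$
\limsup_{h\to0}\Big\|\sum_{i=1}^N\X_{J_i}+|J|\,\hat\Sigma\Big\|_2^2\leq\frac CN.
$$
\end{proposition}

\begin{proof}
Let $Y$ be the block of $\sum_i\X_{J_i}$ on the level $1$, and let $\Sigma_1$ be the restriction of $\Sigma$ to that level. Then $\|Y\|_2^2$ is the sum over $i,i'$ of the integrals of $\cC_4$ over $J_i^2\times J_{i'}^2$, restricted to $t_1>t_2$ and $t_3<t_4$. By Proposition \ref{wick},
$$
\limsup\|Y\|_2^2\leq|J|^2\|\Sigma_1\|_2^2+C\sum_i|J_i|^2.
$$
The same proposition gives $\tau(\hat aY)\to-|J|\int_\cZ a\Sigma_1$ for test functions, hence for all $a\in L^2$. We take $a=\bar\Sigma_1$ and expand the square. The level $2$ is treated symmetrically, and the off-diagonal blocks vanish.
\end{proof}

\section{Estimates on the blocks}

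Divide $[0,\Lambda)$ into $K$ equal intervals. A {\it cell} $\alpha$ is the subset of $\cY_\Lambda$ obtained by fixing the level and the interval that contains $I_1$. Let $\Pi_\alpha$ be the projection onto the eigenvectors of that level for which $hk_1$ lies in that interval. Within each level it acts on $x_1$ only, and
\be\label{trPi}
\tau(\Pi_\alpha)\leq C/K\qquad\text{if }hK\leq1.
\ee
With $X_J$ computed for $B=B_0$, we set
$$
X_J^{\alpha\beta}:=\Pi_\alpha X_J\Pi_\beta=-(X_J^{\beta\alpha})^*,\qquad
\eta_{J,J'}(Y):=\sum_{\alpha,\beta}X_J^{\alpha\beta}\,Y\,X_{J'}^{\beta\alpha}.
$$
A block vanishes unless its two cells are on different levels. Let $\check X_J^{\alpha\beta}$ be obtained from $X_J^{\alpha\beta}$ by replacing with $0$ all the singular values larger than $K^{-1/2}\log K$.

\begin{proposition}\label{blocks}
If $a$ is a test function or $a=1$, then
\be\label{cov}
\lim_{K\to\infty}\limsup_{h\to0}\big\|\eta_{J,J'}(\hat a)+|J\cap J'|\,\widehat{\cK a}\big\|_2=0.
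\ee
Moreover,
\be\label{lind}
\lim_{K\to\infty}\limsup_{h\to0}\sum_{\alpha,\beta}\|X_J^{\alpha\beta}-\check X_J^{\alpha\beta}\|_2^2=0.
\ee
\end{proposition}

\begin{proof}
Let $\alpha$ be on the level $1$ and $\beta$ on the level $2$. The operator $\Pi_\alpha B_0\Pi_\beta$ has the symbol $b_0\one_\cR$, where $\cR=\cR_{\alpha\beta}:=\{y_1\in\alpha,\ y_2\in\beta\}$ is seen as a subset of the $(x_1,\xi_1)$-plane. These sets are disjoint. On $\cR$, both $p_{1,1}$ and $p_{2,1}$ vary by $\ord(1/K)$. Their difference is $(v_2-v_1)(x_1)$. By (A3), $x_1$ and $\xi_1^2$ therefore vary by $\ord(1/K)$ on $\cR$.

In particular, $\max_\cR\la\one_\cR\ra_y\to0$ as $K\to\infty$, for every $y$. Lemma \ref{torus} gives
\be\label{ratecell}
0\leq\Gamma_j[|w|^2\one_\cR]\leq C\,\Theta\,\la\one_\cR\ra_y.
\ee
Since $\sum_\cR\la\one_\cR\ra_y\leq1$, dominated convergence shows that
$$
\theta_K:=\sum_{j,\cR}\big\|\Gamma_j[|w|^2\one_\cR]\big\|_2^2\to0.
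$$
Now $\|\eta_{J,J'}(\hat a)\|_2^2$ is a sum, over pairs $(\cR,\cR')$, of integrals of $\cC_4$. On each level, one of the two terms of \eqref{wick4} sums to the squared norm of $|J\cap J'|\cK a$ on that level. The other vanishes unless $\cR=\cR'$, and sums to $\ord(\theta_K)$. By \eqref{wick2} and density,
$$
\tau(\hat a'\eta_{J,J'}(\hat a))\to-|J\cap J'|\int_\cZ a'\,\cK a\qquad\text{for all }a'\in L^2.
$$
Expanding the square gives \eqref{cov}.

For \eqref{lind}, set $r:=(\log K)^{-1/2}$. For large $K$, the sets $\cR$ that meet $\{|\xi_1|<r\}$ are contained in $\{|\xi_1|<2r\}$. By \eqref{wick2}, their total contribution in the limit is at most $C\,\E'\nu(|\xi_1|<2r)\leq Cr$.

The other sets are crossed at speed at least $2r$, so $\la\one_\cR\ra_y\leq C/(rK)$. This average vanishes unless $y\in\alpha\cup\beta$. By \eqref{wick4} and \eqref{ratecell},
$$
\lim_{h\to0}\|X_J^{\alpha\beta}\|_4^4\leq Cr^{-2}K^{-3}.
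$$
We also have $\|X_J^{\alpha\beta}-\check X_J^{\alpha\beta}\|_2^2\leq K(\log K)^{-2}\|X_J^{\alpha\beta}\|_4^4$. These $\ord(K^2)$ blocks thus contribute $\ord(1/\log K)$.
\end{proof}

\section{Random signs}

Let $\epsilon_{\alpha\beta}=\epsilon_{\beta\alpha}=\pm1$ be independent uniform signs, indexed by the pairs of cells on different levels. Set
$$
B^\epsilon:=\sum\epsilon_{\alpha\beta}\,\Pi_\alpha B_0\Pi_\beta,
$$
where $\alpha$ runs over the level $1$ and $\beta$ over the level $2$. For fixed $K$, this operator has the symbol $\epsilon\,b_0$, where $\epsilon(x_1,\xi_1):=\epsilon_{\alpha\beta}$ on $\cR_{\alpha\beta}$. This section is devoted to the proof of the following.

\begin{proposition}\label{signs}
For every $m$, one has
$$
\lim_{K\to\infty}\limsup_{h\to0}\ \E_\epsilon\|F_h(m,B^\epsilon)-F(m)\|_1=0.
$$
\end{proposition}

In this section, $\tau$ and the $L^p$ norms include the expectation $\E_\epsilon$. The operators $X_J$, $\X_J$, $\A_J$, $U_J$ are those of $B^\epsilon$. The blocks $X_J^{\alpha\beta}$ remain those of Section 6, so that $X_J=\sum\epsilon_{\alpha\beta}X_J^{\alpha\beta}$.

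If the proposition fails, it fails along a sequence $(K,h)$ with $K\to\infty$, in which each $h$ can be taken as small as we wish. By a diagonal choice, we may assume that along this sequence:
\begin{itemize}
\item $hK\leq1$, and $\|B^\epsilon\|_4\leq\|b_0\|_4+1$ for all $\epsilon$;
\item the conclusion of Proposition \ref{area} holds for all $J$ and $N$;
\item the quantities in \eqref{cov} and \eqref{lind} tend to $0$ for all $J,J'$, for $a=1$ and for a countable dense set of test functions.
\end{itemize}
All limits are now taken along this sequence. We write $Y\simeq Y'$ if $\|Y-Y'\|_1\to0$.

For a diagonal operator $Y$, the Cauchy-Schwarz inequality gives
$$
\|\eta_{J,J'}(Y)\|_1^2\leq\tau\big(|Y|\eta_{J,J}(1)\big)\,\tau\big(|Y|\eta_{J',J'}(1)\big)\leq C\|Y\|_2^2.
$$
By density, it follows that
\be\label{cov1}
\eta_{J,J'}(\hat a)\simeq-|J\cap J'|\,\widehat{\cK a}\qquad\text{for all }a\in L^\infty(\cZ).
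\ee

We control only four moments of $X_J$, so we truncate it. For an integer $M\geq1$, let $p_M$ be the indicator function of $\{\Gamma\leq M\}\subset\cZ$.

\begin{lemma}\label{trunc}
For each $J$ and $M$ there are operators $\tilde X^{\alpha\beta}=\Pi_\alpha\tilde X^{\alpha\beta}\Pi_\beta=-(\tilde X^{\beta\alpha})^*$, independent of the signs and zero for cells on the same level, such that
\be\label{T1}
\|\tilde X^{\alpha\beta}\|\leq K^{-1/2}\log K,\qquad\Big\|\sum_{\alpha,\beta}\tilde X^{\alpha\beta}(\tilde X^{\alpha\beta})^*\Big\|\leq2t_0M,
\ee
\be\label{T2}
\sum_{\alpha,\beta}\|\tilde X^{\alpha\beta}-\hat p_MX_J^{\alpha\beta}\hat p_M\|_2^2\to0.
\ee
\end{lemma}

\begin{proof}
Let $Y^{\alpha\beta}:=\hat p_M\check X_J^{\alpha\beta}\hat p_M$ and $S:=\sum Y^{\alpha\beta}(Y^{\alpha\beta})^*$. By \eqref{lind} and \eqref{cov1}, $S\simeq\hat s$, where $s=|J|p_M\cK p_M$ takes values in $[0,t_0M]$. The spectral projection $R:=\one(S\leq2t_0M)$ commutes with all the $\Pi_\alpha$. It satisfies
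$$
\tau((1-R)S)\leq t_0M\,\tau(1-R)+o(1)\leq\tfrac12\tau((1-R)S)+o(1).
$$
Thus $\sum\|(1-R)Y^{\alpha\beta}\|_2^2\to0$. Taking adjoints, the same holds with $1-R$ on the right. The operators $\tilde X^{\alpha\beta}:=RY^{\alpha\beta}R$ have the required properties.
\end{proof}

Set $\tilde X_{J,M}:=\sum\epsilon_{\alpha\beta}\tilde X^{\alpha\beta}$. By \eqref{T2} and \eqref{cov1},
\be\label{Xapprox}
\limsup\|X_J-\tilde X_{J,M}\|_2^2\leq C\int_{\Gamma>M}\Gamma,
\ee
which tends to $0$ as $M\to\infty$.

To two such operators $\tilde X=\tilde X_{J,M}$ and $\tilde X'=\tilde X_{J',M'}$ we associate the map $\tilde\eta(Y):=\sum\tilde X^{\alpha\beta}Y\tilde X'^{\beta\alpha}$. By \eqref{T1} it is uniformly bounded for the operator norm. Its transpose has the same form, so it is also uniformly bounded on $L^1$. By \eqref{T2} and \eqref{cov1}, for bounded $a$,
\be\label{cov2}
\tilde\eta(\hat a)\simeq\hat a',\qquad a':=-|J\cap J'|\,p_Mp_{M'}\,\cK(p_Mp_{M'}a)\in L^\infty(\cZ).
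\ee

A {\it polynomial over} $J$ is a fixed non-commutative polynomial in the operators $\hat a$, $a\in L^\infty(\cZ)$, and $\tilde X_{J',M}$, $J'\subset J$. Let $\cP(Y):=\sum_\alpha\Pi_\alpha Y\Pi_\alpha$. We say that a sequence $Y$ has the {\it average} $\av(Y)\in L^1(\cZ)$ if
$$
\cP(Y)\simeq\widehat{\av(Y)}.
$$
In that case $\diag Y\to\av(Y)$ in $L^1$. Moreover $\|\av(Y)\|_1\leq\limsup\|Y\|_1$, $\|\av(Y)\|_\infty\leq\limsup\|Y\|$, and $\av(\hat aY)=a\av(Y)$. We call $Y$ an {\it $L^q$-limit} of the sequences $Y_k$ if $\limsup\|Y-Y_k\|_q\to0$ as $k\to\infty$. Since $\cP$ is a contraction, averages pass to $L^1$-limits.

\begin{lemma}\label{moments}
Every polynomial $Y$ has a bounded average, and $\limsup\|Y\|_p\leq C_Y$ for all $p<\infty$, with $C_Y$ independent of $p$. If $|J\cap J'|=0$, if $Y,Y'$ are polynomials over $J$, and if $Z$ is a polynomial over $J'$, then
\be\label{markov}
\av(Y'ZY)=\av\big(Y'\,\widehat{\av(Z)}\,Y\big).
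\ee
\end{lemma}

\begin{proof}
Consider a monomial $Y=\hat a_0\tilde X_1\hat a_1\cdots\tilde X_k\hat a_k$. The $\hat a_i$ commute with the $\Pi_\alpha$, so
$$
\cP(Y)=\sum_\gamma\epsilon_\gamma Y_\gamma.
$$
Here $\gamma$ runs over the closed walks of length $k$ on the set of cells, $\epsilon_\gamma$ is the product of the signs along $\gamma$, and $Y_\gamma$ is the corresponding product of blocks.

Let $\varpi$ be a non-crossing pairing of $\{1,\dots,k\}$. We call $\gamma$ compatible with $\varpi$ if paired steps run through the same edge in opposite directions. This implies $\epsilon_\gamma=1$. Let $Y_\varpi$ be the sum of $Y_\gamma$ over the compatible walks, and let $N(\gamma)$ be the number of non-crossing pairings with which $\gamma$ is compatible. Then
$$
\Big\|\cP(Y)-\sum_\varpi Y_\varpi\Big\|_2^2=\sum_{\gamma,\gamma'}(1-N(\gamma))(1-N(\gamma'))\,\E_\epsilon(\epsilon_\gamma\epsilon_{\gamma'})\,\tau(Y_\gamma Y_{\gamma'}^*).
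$$
In a non-zero term, the two walks have the same base point, and together they use each edge an even number of times. So they visit at most $k+1$ cells. If they visit exactly $k+1$, their graph is a tree and each edge is used twice. Each walk is then the contour of a subtree, so $N(\gamma)=1$ and the term vanishes. There remain $\ord(K^k)$ terms. By \eqref{T1} and \eqref{trPi}, each of them is $\ord(K^{-k-1}(\log K)^{2k})$. Hence $\cP(Y)\simeq\sum_\varpi Y_\varpi$.

The operator $Y_\varpi$ is obtained from the monomial by repeatedly replacing an innermost pair $\tilde X(\cdots)\tilde X'$ with $\tilde\eta(\cdots)$. By \eqref{cov2}, the $L^1$ bound on $\tilde\eta$, and induction, $Y_\varpi\simeq\hat a_\varpi$ for a bounded function $a_\varpi$. Thus $\av(Y)=\sum_\varpi a_\varpi$.

There are at most $4^k$ non-crossing pairings of $2k$ points. By \eqref{T1}, $\limsup\|\tilde X_{J,M}\|_{2k}^{2k}\leq C(8t_0M)^k$. H\"older's inequality then gives the bound on $\|Y\|_p$.

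Finally, $a_\varpi=0$ as soon as $\varpi$ pairs two intervals whose intersection has length $0$. In $\av(Y'ZY)$, the factors of $Z$ are therefore paired among themselves. Summing first over their pairings gives \eqref{markov}.
\end{proof}

We now pass from polynomials to the propagator. A sequence is {\it approximable over} $J$ if it is bounded in every $L^p$, $p<\infty$, and is an $L^q$-limit of polynomials over $J$ for every $q<2$. Such sequences have averages. They form an algebra stable under adjoints: one replaces the factors of a product one after the other, using H\"older's inequality.

The identity \eqref{markov} extends to approximable $Y,Y',Z$ that are bounded in norm. Indeed, we first approximate $Y$ and $Y'$ when $Z$ is a polynomial, and then we approximate $Z$ in $L^1$.

\begin{lemma}\label{Uapprox}
The sequence $U_J$ is approximable over $J$. For bounded $a$, one has in $L^1(\cZ)$
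\be\label{short1}
\av(U_J)=1-|J|\Sigma+\ord(|J|^{5/4}),
\ee
\be\label{short2}
\av(U_J^*\hat aU_J)=a+|J|La+\ord(|J|^{5/4}\|a\|_\infty).
\ee
\end{lemma}

\begin{proof}
By \eqref{Xapprox}, $X_J$ is an $L^2$-limit of polynomials over $J$. Letting $M\to\infty$ in \eqref{cov2}, we get
$$
\av(X_J)=0,\qquad\av(X_J\hat aX_{J'})=-|J\cap J'|\,\cK a.
$$
Next, $\X_J=\sum_{i>i'}X_{J_i}X_{J_{i'}}+\sum_i\X_{J_i}$. By Proposition \ref{area}, $\X_J$ is an $L^1$-limit of polynomials over $J$, and $\av(\X_J)=-|J|\Sigma$. In particular, $X_J$ and $\A_J$ are $L^1$-limits of skew-adjoint polynomials.

If $Y$ is a skew-adjoint polynomial, then
$$
\limsup\Big\|e^Y-\sum_{l<k}\frac{Y^l}{l!}\Big\|_2\leq\limsup\frac{\|Y\|_{2k}^k}{k!}\leq\frac{C_Y^k}{k!},
$$
so $e^Y$ is approximable. For unitary operators one has $\|U-U'\|_2^2\leq2\|U-U'\|_1$. Hence a unitary $L^1$-limit of approximable unitaries is approximable. This applies to $e^{X_J}$ and $e^{\A_J}$, and then, by \eqref{prodZ}, to $U_J$.

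By \eqref{expZ}, we have $U_J=1+X_J+\X_J+O_3$ and, for $\|a\|_\infty\leq1$,
$$
U_J^*\hat aU_J=\hat a+(X_J+\X_J)^*\hat a+\hat a(X_J+\X_J)-X_J\hat aX_J+O_3.
$$
We take averages and use $\Sigma+\bar\Sigma=\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{signs}]
Set $\cT_Ja:=\av(U_J^*\hat aU_J)$. This map contracts the $L^\infty$ and $L^1$ norms. Divide $[0,t]$ into $N$ consecutive intervals $J_i$ of length $\delta=t/N$. By \eqref{markov},
$$
\cT_{[0,t]}=\cT_{J_1}\cdots\cT_{J_N},\qquad\av(U_{[0,t]})=\prod_i\av(U_{J_i}).
$$
Therefore
$$
\cT_{[0,t]}a-e^{tL}a=\sum_{i=1}^N\cT_{J_1}\cdots\cT_{J_{i-1}}\big(\cT_{J_i}-e^{\delta L}\big)e^{(N-i)\delta L}a.
$$
By \eqref{short2} and \eqref{taylorL}, this is $\ord(N^{-1/4})$ in $L^1$. Since $N$ is arbitrary, $\cT_{[0,t]}a=e^{tL}a$. Similarly, \eqref{short1} and the bound $|e^{-\delta\Sigma}-1+\delta\Sigma|\leq\delta^2|\Sigma|^2$ give $\av(U_{[0,t]})=e^{-t\Sigma}$. Thus $\E_\epsilon\|F_h(m,B^\epsilon)-F(m)\|_1\to0$ along our sequence, which contradicts its choice.
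\end{proof}

\section{Shears and end of the proof}

Let $\cQ$ be the countable set of pairs $\mu=(\mu_1,\mu_2)$ of functions of the form of $m_j$ in \eqref{shear}, with finitely many non-zero coefficients, all rational and of arbitrary size. In this section and in Appendix 1 we write $(x,\xi)$ for $(x_1,\xi_1)$. For $\mu\in\cQ$, set
$$
\varphi_j(x,\xi):=\int_0^\xi\mu_j\big(v_j(x)+\xi^2-\eta^2\big)d\eta,\qquad\Phi_\mu:=\varphi_1-\varphi_2.
$$
We write $F_h(m):=F_h(m,B_0)$, where $B_0$ is defined with the potentials of $m$. The next proposition is a semiclassical version of Lax's isospectral deformations \cite{Lax}.

\begin{proposition}\label{gauge}
For every $m$ and every $\mu\in\cQ$, there is an operator $B^\mu$ as in Section 5, with the symbol $e^{i\Phi_\mu}b_0$, such that
$$
\|F_h(m+h\mu)-F_h(m,B^\mu)\|_1=\ord(h^{1/2}).
$$
\end{proposition}

\begin{proof}
Fix $j$. For $0\leq s\leq1$, let $P_s$ be the operator $P_{j,1}$ for the shear $m+sh\mu$, and let $p_s=\xi^2+v_s$ be its symbol. Differentiating \eqref{shear} gives $\partial_sv_s=-h\mu_j(v_s)v_s'$. The function $\varphi_s:=\int_0^\xi\mu_j(p_s-\eta^2)d\eta$ satisfies
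$$
\{p_s,\varphi_s\}=(2\xi\partial_x-v_s'\partial_\xi)\varphi_s=-\mu_j(v_s)v_s'.
$$
Thus $\partial_sp_s=h\{p_s,\varphi_s\}$. Let $\tilde\chi\in C_0^\infty(\R)$ be real and equal to $1$ near all the energies of action at most $\Lambda$, and set $S_s:=\Op(\tilde\chi(p_s)\varphi_s)$. In the Weyl calculus,
$$
i[P_s,S_s]=h\Op\big(\tilde\chi(p_s)\{p_s,\varphi_s\}\big)+\ord(h^3).
$$
Let $\psi_s$ be the $k$-th normalized eigenfunction of $P_s$, with $hk<\Lambda$, and let $\lambda_s$ be its eigenvalue. Then $(\partial_sP_s-i[P_s,S_s])\psi_s=\ord(h^3)$. Differentiating the eigenvalue equation, we get
$$
\partial_s\lambda_s=\ord(h^3),\qquad(P_s-\lambda_s)(\partial_s\psi_s+iS_s\psi_s)=\ord(h^3).
$$
The gaps are at least $h/C$. Hence $\partial_s\psi_s+iS_s\psi_s$ is a multiple of $\psi_s$ up to $\ord(h^2)$, and the coefficient is purely imaginary because $\|\psi_s\|=1$. Let $G_j$ be the value at $s=1$ of the solution of $\partial_sG=-iS_sG$, $G|_{s=0}=1$. It is a unitary pseudodifferential operator, equal to $1$ plus an operator with symbol bounded in $\mathcal S$. Its principal symbol is $e^{-i\tilde\chi(p_{j,1})\varphi_j}$. With a suitable choice of the phase of $\psi_1$,
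$$
\psi_1=G_j\psi_0+\ord(h^2),
$$
uniformly in $k$. There are $\ord(h^{-1})$ values of $k$. On the span of these eigenfunctions, the isometry $\psi_0\mapsto\psi_1$ therefore differs from $G_j$ by $\ord(h^{3/2})$ in norm.

These isometries identify the spaces $\cH_h$ of $m$ and of $m+h\mu$. They preserve the operators $\hat a$, and the vectors $\phi_y$ up to phases. Under this identification $H_0$ changes by $\ord(h^3)$. Since $W$ and $W^*$ are uniformly bounded on the subspaces involved, the operator $B_0$ of $m+h\mu$ becomes
$$
B^\mu+\ord(h^{3/2}),\qquad B^\mu:=\chi(P_{1,1})\,G_1^*WG_2\,\chi(P_{2,1}).
$$
The operator $B^\mu$ has the announced symbol. The two Hamiltonians differ by $\ord(h^{5/2})$, and they act during a time $\ord(h^{-2})$. Duhamel's formula gives the result.
\end{proof}

Although $\mu$ consists of functions of one variable, the phases $\Phi_\mu$ are as rich as the symmetry in $\xi$ allows.

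\begin{lemma}\label{dense}
On any square $[-R,R]^2$, every real measurable function that is odd in $\xi$ is a limit in measure of functions $\Phi_\mu$ with $\mu\in\cQ$.
\end{lemma}

\begin{proof} See Appendix 1. \end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
Let $\theta>0$, and first fix $m$. By Proposition \ref{signs}, there is $K$ such that
$$
\limsup_{h\to0}\E_\epsilon\|F_h(m,B^\epsilon)-F(m)\|_1\leq\theta.
$$
Each function $\epsilon(x,\xi)$ is even in $\xi$. So it equals $e^{i\Phi}$ almost everywhere, with the odd function $\Phi:=\pi\,{\rm sgn}(\xi)\one_{\{\epsilon=-1\}}$. By Lemma \ref{dense}, we can choose $\mu(\epsilon)\in\cQ$ so that
$$
\lim_{h\to0}\|B^{\mu(\epsilon)}-B^\epsilon\|_4=\|(e^{i\Phi_{\mu(\epsilon)}}-\epsilon)b_0\|_4
$$
is as small as we wish. By \eqref{cont} and Proposition \ref{gauge}, we obtain a finite list $\mu^1,\dots,\mu^r$ in $\cQ$ such that
\be\label{list}
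\limsup_{h\to0}\frac1r\sum_{i=1}^r\|F_h(m+h\mu^i)-F(m)\|_1\leq2\theta.
\ee

The maps $F_h$ and $F$ are measurable in $m$ and uniformly bounded. There are only countably many lists. We can therefore divide the set of shears into countably many measurable parts, on each of which \eqref{list} holds with a single list.

Let $\mathcal M$ be one of these parts, and let $\mu\in\cQ$. The translation by $h\mu$ moves finitely many coordinates $\zeta_{j,k}$, each by $\ord(h)$. In these coordinates the measure is Lebesgue's. Extend $\one_{\mathcal M}$ and $\one_{\mathcal M}F$ by $0$ outside the cube. Their translates converge to them in $L^1$, by the continuity of translations. A change of variables then gives
$$
\int_{\mathcal M}\|F_h(m+h\mu)-F(m)\|_1\,dm=\int_{\mathcal M}\|F_h(m)-F(m)\|_1\,dm+o(1).
$$
We average this identity over the list, and we apply Fatou's lemma to \eqref{list}:
$$
\limsup_{h\to0}\int_{\mathcal M}\|F_h(m)-F(m)\|_1\,dm\leq2\theta\int_{\mathcal M}dm.
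$$
The integrand is bounded, so we can sum over the parts. Since $\theta$ is arbitrary, $\int\|F_h(m)-F(m)\|_1\,dm\to0$. By the reductions of Sections 3 and 5, this proves \eqref{main1} and \eqref{main2}.
\end{proof}

\section{Appendix 1: proof of Lemma \ref{dense}}

The functions $\Phi_\mu$ are odd in $\xi$, so we work on $\xi>0$. Let $\mathcal G$ be their closure for the convergence in measure. It is a real vector space. By the Weierstrass theorem, it contains $\varphi_1$ and $\varphi_2$ for all continuous $\mu_1$ and $\mu_2$.

We first show that $\mathcal G$ contains every measurable function of $(v_j(x),\xi)$. In the variables $v=v_j(x)$ and $p=v+\xi^2$,
$$
\varphi_j=\frac12\int_v^p\frac{\mu_j(E)}{\sqrt{p-E}}\,dE.
$$
The image of the Lebesgue measure is finite and absolutely continuous on a triangle $\{0\leq v<p\leq E_2\}$. Fix $E_1\in(0,E_2)$ and a small $\delta>0$, and let $\mu_j$ be supported in $[E_1,E_1+\delta]$. Then $\varphi_j=0$ if $p<E_1$ or $v>E_1+\delta$. If $v<E_1$ and $p\geq E_1+2\delta$, then $\varphi_j$ depends on $p$ only.

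The functions of $p$ obtained in this way are dense in $C([E_1+2\delta,E_2])$. Indeed, if a measure $\varrho$ annihilates them, then $\int(p-E)^{-1/2}d\varrho(p)=0$ for $E\in[E_1,E_1+\delta]$. Differentiating in $E$ gives $\int(p-E_1)^{-k-1/2}d\varrho(p)=0$ for all $k\geq0$. By the Weierstrass theorem, $\varrho=0$.

Letting $\delta\to0$, we see that $\one_{\{v<E_1<p\}}\,g(p)\in\mathcal G$ for every continuous $g$. Taking differences and limits, we obtain the indicator function of any closed rectangle inside the triangle. These functions span a dense subspace, which proves the claim.

Next we show that every measurable function $\Psi(x)$ is almost everywhere a difference $\Psi_1-\Psi_2$, where $\Psi_j$ is a measurable function of $v_j(x)$. Let $z_j$ be the minimum point of $v_j$. Let $\iota_j$ be the decreasing involution of $\R$ such that $v_j\circ\iota_j=v_j$. We need $\Psi_j\circ\iota_j=\Psi_j$.

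Since $(v_2-v_1)'\neq0$, we have $z_1\neq z_2$, say $z_1<z_2$. The increasing homeomorphism $\iota_2\circ\iota_1$ has no fixed point. Indeed, if $\iota_1(x)=\iota_2(x)=\tilde x$, then $v_2-v_1$ takes the same value at $x$ and $\tilde x$. This forces $\tilde x=x$, and thus $x=z_1=z_2$.

Consequently, the images of $\Delta_0:=[z_1,z_2]$ under the group generated by $\iota_1$ and $\iota_2$ are consecutive intervals $\Delta_k$, $k\in\mathbb Z$, that cover $\R$. They satisfy
$$
\iota_1(\Delta_k)=\Delta_{-1-k},\qquad\iota_2(\Delta_k)=\Delta_{1-k}.
$$
On $\Delta_0$ we set $\Psi_1=\Psi$ and $\Psi_2=0$. Suppose that both functions are defined on the $\Delta_k$ with $|k|\leq l$. The symmetries determine $\Psi_1$ on $\Delta_{-l-1}$ and $\Psi_2$ on $\Delta_{l+1}$. On each of these two intervals, the equation $\Psi_1-\Psi_2=\Psi$ then defines the other function. This constructs $\Psi_1$ and $\Psi_2$.

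It follows that $\mathcal G$ contains all the products $\Psi(x)g(\xi)$. Their span is dense. \qed

\section{Appendix 2: proof of Corollary \ref{therm}}

The function $f$ is a sum of functions of one variable, whose derivatives are bounded away from $0$. The projection of a torus onto $\R^n$ is a box that contains the minimum point of the potential. If the energy is large, one side of this box extends far in both directions, and then $f$ takes both signs. So $E_*$ exists.

By Theorem \ref{mainth} and dominated convergence, it is enough to prove, for fixed parameters, that $e^{tL}a\to a_{\rm mc}(\cE)$ in $L^2(\{E_*<\cE\leq E_0\})$. By the spectral theorem, $e^{tL}a$ converges to the orthogonal projection $a_\infty$ of $a$ onto the invariant functions. Bounded functions of $\cE$ are invariant. It therefore suffices to show that $a_\infty$ is a function of $\cE$.

The function $a_\infty$ is bounded and satisfies $La_\infty=0$. By \eqref{dirichlet}, $a_\infty(y_1)=a_\infty(y_2)$ almost everywhere for $\nu$. Consider a torus of energy larger than $E_*$. The function $f$ vanishes at an interior point of its box, so the torus contains a point where $f=0$ and all the $\xi_i$ are non-zero. At this point $w\neq0$. Moreover, $(I^1,I^2)$ are local coordinates there, because $\{p_{1,i},p_{2,i}\}=2\xi_i\partial_if\neq0$. In these coordinates, $\nu$ has a positive density on the hypersurface $\cE(y_1)=\cE(y_2)$.

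By Fubini's theorem, near the two tori through this point, $a_\infty$ coincides almost everywhere with one and the same function of the energy. On each level, the set of tori of a given energy is connected. Hence $a_\infty$ is a function of $\cE$. \qed

\end{document}
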